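\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\RK}{\operatorname{RK}}
\newcommand{\SK}{\operatorname{SK}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\dlog}{\operatorname{dlog}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

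\begin{document}
\title{Reduced norms over function fields of $p$-adic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the function field of a curve over a $p$-adic field, and let $A$ be a central simple $F$-algebra. We prove that $\lambda\in F^\times$ is a reduced norm from $A$ if and only if $[A]\cup(\lambda)$ vanishes in $H^3(F,\QQ/\ZZ(2))$, and if and only if $\lambda$ is a reduced norm over every divisorial completion of $F$. This settles Suslin's conjecture on reduced norms for these fields, and the Hasse principle conjectured by Colliot-Th\'el\`ene, Parimala and Suresh for the groups $\SL_1(A)$. Both were known when the index of $A$ is squarefree or prime to $p$. For odd $p$, we deduce the Hasse principle for all simply connected groups of classical type.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a finite extension $K$ of $\QQ_p$.

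\subsection{Reduced norms and the Rost kernel}

Let $A$ be a central simple algebra over a field $L$ of characteristic $0$. If $\lambda\in L^\times$ is a reduced norm from $A$, then $[A]\cup(\lambda)=0$. One thus has a homomorphism
\[
H^1(L,\SL_1(A))=L^\times/\Nrd(A^\times)\longrightarrow H^3(L,\QQ/\ZZ(2)),
\]
which is the Rost invariant of $\SL_1(A)$ up to sign. Merkurjev and Suslin \cite{MS82} proved that it is injective when the index of $A$ is squarefree. For general $A$, Suslin \cite{Sus85} conjectured that the \emph{Rost kernel} $\{\lambda\mid [A]\cup(\lambda)=0\}$ is generated by the groups $\Nrd((A^{\otimes i})^\times)^i$ for $i\ge1$. This fails over some fields, but it is expected over fields of cohomological dimension $3$; see \cite{HW20}.

\subsection{Function fields of $p$-adic curves}

The basic arithmetic example in cohomological dimension $3$ is the function field $F$ of a curve over $K$. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS12} conjectured that a torsor under a semisimple simply connected $F$-group is trivial as soon as it is trivial over the completion $F_v$ at every discrete valuation $v$. For $\SL_1(A)$ this is an analogue of the Hasse--Schilling--Maass norm theorem.

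Parimala, Preeti and Suresh \cite{PPS18} proved this Hasse principle, together with the injectivity of the Rost invariant, for algebras of index prime to $p$. Their proof uses the explicit description of tamely ramified Brauer classes near the closed points of a regular model of $F$. An algebra of $p$-power index can be wildly ramified along the whole special fiber, and then that description does not apply.

\subsection{Main results of the paper}

We remove the restriction on the index. A discrete valuation of $F$ is called \emph{divisorial} if it comes from a point of codimension one on a regular projective model of $F$ over $\OO_K$.

\begin{theorem}[Theorem \ref{main}]\label{intromain}
Let $F$ be the function field of a curve over $K$, let $A$ be any central simple $F$-algebra, and let $\lambda\in F^\times$. The following are equivalent.
\begin{enumerate}
\item $\lambda$ is a reduced norm from $A$.
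\item $\lambda$ is a reduced norm from $A\otimes_FF_v$ for every divisorial valuation $v$.
\item $[A]\cup(\lambda)=0$ in $H^3(F,\QQ/\ZZ(2))$.
\end{enumerate}
\end{theorem}

The prime $p=2$ is allowed. Suslin's group lies between $\Nrd(A^\times)$ and the Rost kernel, so his conjecture holds over $F$. Combined with \cite{PS20}, the theorem has the following consequence.

\begin{theorem}[Theorem \ref{classical}]
Assume that $p$ is odd. Then the conjecture of Colliot-Th\'el\`ene, Parimala and Suresh holds for every semisimple simply connected $F$-group of classical type.
\end{theorem}

\begin{remark}
We do not treat exceptional groups. For $p=2$ we treat only inner type $A$.
\end{remark}

Here is the idea of the proof. We never describe $A$ at the closed points of a fixed model. We work instead over the henselizations of $F$ at all valuations, including the non-discrete ones, and only afterwards choose a model on which to patch. The local input is the following.

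\begin{theorem}[Theorems \ref{discrete}, \ref{SK1} and \ref{thin}]
The Rost kernel of every central simple algebra equals its group of reduced norms over the following fields:
\begin{enumerate}
\item complete discretely valued fields of characteristic $0$ whose residue field is a local or global field of characteristic $p$;
\item henselizations of $F$ at rank one valuations which extend that of $K$ and have residue field algebraic over $\FF_p$.
\end{enumerate}
In case \textup{(1)}, if the residue field is local, all reduced Whitehead groups $\SK_1$ vanish.
\end{theorem}

\begin{remark}
The main point is that, at the valuations that matter, a wild class of period $p$ has index $p$. As a model case, let $x$ and $b$ be two independent coordinates with $x$ small, and consider the symbol $\{1-x,b\}$. Any perturbation of higher order has the shape $\{1-xz,b\}+\{1-xy,x\}$, up to terms of still higher order. The first summand is absorbed by changing $1-x$. The second is approximately $\{1-x,1-y\}$, so it is absorbed by changing $b$.
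\end{remark}

\subsection{Relation to other work}

The closest earlier result is \cite{PPS18}. For other classical groups, the Hasse principle is due to Preeti \cite{Pre13}, Hu \cite{Hu14} and Parimala--Suresh \cite{PS20}, under restrictions on $p$ or on the index. Wild Brauer classes over $F$ were studied by Parimala and Suresh in \cite{PS14}, in connection with the period-index problem.

The filtration on symbols that we use is that of Kato and Bloch--Kato \cite{Kat82,BK86}. For two-dimensional local fields, the description of reduced norms goes back to Kato's class field theory \cite{Kat79}. Our proof that $\SK_1$ vanishes follows Wang's argument for number fields \cite{Wan50}.

The global step uses field patching \cite{HH10,HHK15}. The factorization in Lemma \ref{factor} follows Krashen \cite{Kra10} and Gille--Parimala \cite{GP23}. Local-global principles with respect to all rank one valuations appear in the work of Mehmeti \cite{Meh19} and of Harbater--Hartmann--Karemaker--Pop \cite{HHKP19}. Our passage from valuations to a sufficiently fine model follows the latter.

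\subsection{Organization of the paper}

Section \ref{recollections} lists the results that we quote. In Section \ref{symbols} we prove the absorption lemma for symbols. We apply it to discrete valuations in Section \ref{secdiscrete}, and to valuations with algebraic residue field in Section \ref{secthin}. The global theorems are proved in Section \ref{applications}.

\subsection*{Notations and conventions}

The letter $F$ denotes a function field in one variable over $K$, and $\varpi$ a uniformizer of $K$. The letter $\ell$ denotes a prime, which may equal $p$. For a field $L$ of characteristic $0$ we put $H^3(L)=H^3(L,\QQ/\ZZ(2))$. For $\alpha\in\Br(L)$, we write $\Nrd(\alpha)\subset L^\times$ for the group of reduced norms of any algebra in the class $\alpha$, and
\[
\RK(\alpha)=\{\lambda\in L^\times\mid \alpha\cup\lambda=0\text{ in }H^3(L)\}.
\]
The cyclic class attached to a character $\chi$ and an element $a$ is $(\chi,a)=\chi\cup a$. Valuations are written additively.

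\section{Recollections on reduced norms and arithmetic surfaces}\label{recollections}

\subsection{Reduced norms and Galois cohomology}

Let $L$ be a field of characteristic $0$ and $\alpha\in\Br(L)$. We use the following standard facts without comment. We have $\Nrd(\alpha)\subset\RK(\alpha)$, and $N_{L'/L}(\Nrd(\alpha_{L'}))\subset\Nrd(\alpha)$ for every finite extension $L'/L$. Each of $\Nrd(\alpha)$ and $\RK(\alpha)$ is the intersection of the corresponding groups for the primary components of $\alpha$. An extension of degree prime to $\ell$ does not change the index of an $\ell$-primary class.

\begin{theorem}[\cite{MS82,Sus85,Voe11}]\label{MS}
Let $L$ be a field of characteristic $0$.
\begin{enumerate}
\item $H^3(L)[\ell]=H^3(L,\mu_\ell^{\otimes2})$. If $\zeta_\ell\in L$, there are isomorphisms $K_2^M(L)/\ell\cong\Br(L)[\ell]$ and $K_3^M(L)/\ell\cong H^3(L)[\ell]$ compatible with products. A symbol $\{a,b\}$ has index dividing $\ell$.
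\item If $\alpha$ has prime index, then $\RK(\alpha)=\Nrd(\alpha)$.
\item If $L$ has cohomological dimension at most $2$, then $\Nrd(\alpha)=L^\times$ for all $\alpha$.
\end{enumerate}
\end{theorem}

The next statement is a case of Albert's theorem on $p$-algebras \cite[Chapter 9]{GS17}, since every class of period $p$ is split by $\kappa^{1/p}$.

\begin{proposition}\label{Albert}
Let $\kappa$ be a field of characteristic $p$ with $[\kappa:\kappa^p]=p$, and let $\theta\in\kappa\setminus\kappa^p$. Every element of $\Br(\kappa)[p]$ equals $(\chi,\theta)$ for some $\chi\in H^1(\kappa,\ZZ/p)$.
\end{proposition}

\subsection{Complete discretely valued fields}

\begin{definition}
An \emph{admissible field} is a complete discretely valued field $E$ of characteristic $0$ whose residue field $\kappa$ is a finite extension of $\QQ_p$, of $\FF_p((x))$ or of $\FF_p(x)$. A class in $\Br(E)$ is \emph{tame} if an unramified extension splits it, and \emph{wild} otherwise.
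\end{definition}

Finite extensions of admissible fields are admissible. Over $\kappa$, period equals index and all reduced norms are surjective. If $\kappa$ has characteristic $0$, every class over $E$ is tame. Otherwise $[\kappa:\kappa^p]=p$. We identify $\Br(\kappa)$ and $H^1(\kappa,\QQ/\ZZ)$ with their unramified lifts to $E$. We denote by $\mm$ the maximal ideal of $\OO_E$, and by $\pi$ a uniformizer.

\begin{theorem}\label{Katolocal}
Let $E$ be admissible.
\begin{enumerate}
\item \textup{(\cite[Section 5]{JW90})} Every tame class is uniquely of the form $\gamma+(\chi,\pi)$ with $\gamma\in\Br(\kappa)$ and $\chi\in H^1(\kappa,\QQ/\ZZ)$. Let $\kappa'/\kappa$ be the cyclic extension defined by $\chi$, let $n$ be its degree, and let $d$ be the index of $\gamma_{\kappa'}$. Then the underlying division algebra has degree $nd$ and ramification index $n$.
\item \textup{(\cite{Kat82}, \cite[Section 1]{Kat86})} The map $\Br(\kappa)\to H^3(E)$, $\gamma\mapsto\gamma\cup\pi$, is an isomorphism.
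\end{enumerate}
\end{theorem}

\begin{remark}\label{residue}
By Hensel's lemma, every unit $u$ is a reduced norm for every $\gamma\in\Br(\kappa)$, so $\gamma\cup u=0$. Hence the isomorphism in (2) does not depend on $\pi$. Under it, $\chi\cup a\cup b$ corresponds to $\pm(\chi,\partial(a,b))$, where $\chi$ is unramified and $\partial(a,b)\in\kappa^\times$ is the tame symbol. Note also that $1+\mm$ consists of norms from any unramified extension, so $\tau\cup(1+\mm)=0$ for tame $\tau$.
\end{remark}

\subsection{Models and valuations}

A \emph{model} of $F$ is a regular, flat, projective $\OO_K$-scheme with function field $F$. Models exist by resolution of singularities for excellent surfaces.

\begin{theorem}[{\cite[Proposition 5.2]{Kat86}}]\label{Katoglobal}
The map $H^3(F)\to\prod_vH^3(F_v)$ is injective, where $v$ runs over the divisorial valuations. This includes the $p$-primary part.
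\end{theorem}

Let $R_0\subset R_1\subset\cdots$ be the local rings at a sequence of closed points of models, each lying above the previous one on its blowup. Then $\bigcup R_n$ is a valuation ring of $F$ with residue field algebraic over $\FF_p$ \cite[Lemma 12]{Abh56}. In particular it is the only valuation ring of $F$ dominating all the $R_n$.

\begin{definition}
A valuation of $F$ is \emph{thin} if it has rank one, extends the valuation of $K$, and has residue field algebraic over $\FF_p$. A \emph{thin field} is the henselization of some $F$ at a thin valuation.
\end{definition}

The value group of a thin field has rational rank $1$ or $2$. A finite extension of a thin field is thin, with the same rational rank.

\begin{lemma}\label{charts}
Let $(L,v)$ be a thin field with value group $\Gamma$, and let $S\subset L^\times$ be finite. There is a two-dimensional regular local ring $R\subset L$ with finite residue field, dominated by $\OO_L$, with parameters $s,t$ such that
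\[
S\cup\{p\}\subset R^\times s^{\ZZ}t^{\ZZ}\quad\text{and}\quad S\cap\OO_L\subset R.
\]
If $\Gamma$ has rational rank $2$, then the residue field of $L$ is finite, and we can arrange that $\Gamma=\ZZ v(s)\oplus\ZZ v(t)$.
\end{lemma}

\begin{proof}
Write $L$ as the henselization of a field $F$ containing $S$. The center of $v$ on any model is a closed point. Blowing up the centers successively, we obtain rings $R_n$ whose union is $\OO_L\cap F$. By embedded resolution of curves, the divisors of the elements of $S\cup\{p\}$ are supported on a strict normal crossings divisor of $\operatorname{Spec}R_n$ for all large $n$. Take $R=R_n$.

In rational rank $2$, add to $S$ two elements with independent values, so that $v(s)$ and $v(t)$ are independent. Modulo any power of the maximal ideal, an element of $R$ is a sum of unit multiples of distinct monomials $s^it^j$, and these have distinct values. So every nonzero element of $R$ is a unit multiple of some $s^it^j$ plus an element of larger value. This determines the value group and the residue field.
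\end{proof}

\section{Wild symbols}\label{symbols}

In this section, $(L,v)$ is a henselian field of rank one, of characteristic $0$ and residue characteristic $p$, which contains $\zeta_p$. We put $k_n=K_n^M(L)/p$ and
\[
\epsilon=v\big((\zeta_p-1)^p\big)=\tfrac{p}{p-1}\,v(p).
\]
Recall that $L((1+x)^{1/p})/L$ is unramified if $v(x)\ge\epsilon$, and trivial if $v(x)>\epsilon$. Every unramified cyclic extension of degree $p$ arises in this way.

\subsection{The unit filtration}

We fix a local ring $(R,\mm)$ and a subgroup $\Lambda\subset L^\times$ of one of two kinds.
\begin{enumerate}
\item[(D)] The valuation is discrete, $R=\OO_L$ and $\Lambda=L^\times$.
\item[(S)] The field $L$ is thin, $R$ is as in Lemma \ref{charts}, and $\Lambda=R^\times s^{\ZZ}t^{\ZZ}$.
\end{enumerate}

\begin{definition}
A \emph{monomial} is an element of $\Lambda\cap\mm$, and a \emph{monomial ideal} is an ideal generated by monomials. For a monomial ideal $I$, let $U(I)\subset k_2$ be the subgroup generated by the $\{u,y\}$ with $u\in1+I$ and $y\in\Lambda$.
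\end{definition}

Products of monomial ideals are monomial, and $U(\mm^N)=0$ for $N$ large. We will use the identity
\begin{equation}\label{identity}
\{1-x,\,1-y\}=-\Big\{1+\frac{xy}{1-x},\ x(1-y)\Big\}\qquad(x,y\in\mm,\ x\ne0).
\end{equation}
It follows by expanding the Steinberg relation $\{1-x(1-y),x(1-y)\}=0$.

\begin{lemma}\label{filtration}
Let $I$ be a monomial ideal.
\begin{enumerate}
\item Modulo $L^{\times p}$, the group $1+I$ is generated by the $1-m$, where $m\in I$ is a monomial.
\item $\{1+I,\,1+\mm\}\subset U(I\mm)$.
\item Let $n$ be a monomial and $m\in n^p(1+\mm)$. Then $1-m\in L^{\times p}\cdot(1+m\mm+pnR)$. If $v(m)<\epsilon$, then $v(pn)>v(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every element of $R$ is a sum of units, so every element of $1+I$ is $1-\sum m_i$ with monomials $m_i\in I$. It agrees with $\prod(1-m_i)$ up to a factor in $1+I^2$. Repeating this until the remaining factor is a $p$-th power gives (1). Part (2) follows from (1) and \eqref{identity}. For (3), use $(1-n)^p\equiv1-n^p\bmod pn$ and $v(pn)=v(p)+v(m)/p$.
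\end{proof}

\subsection{Absorption}

\begin{definition}
A pair $(a,b)$ of elements of $\Lambda$ is \emph{generating} if for every monomial ideal $I$ we have
\[
U(I)=\{1+I,a\}+\{1+I,b\}+U(I\mm).
\]
\end{definition}

By Lemma \ref{filtration}(2), a generating pair stays generating when $a$ and $b$ are multiplied by elements of $1+\mm$.

\begin{proposition}\label{absorption}
Let $\beta\in k_2$.
\begin{enumerate}
\item If $\beta\in\{a,b\}+U(\mm)$ with $(a,b)$ generating, then $\beta=\{a',b'\}$ for some $a'\in a(1+\mm)$ and $b'\in b(1+\mm)$.
\item If $\beta\in\{1-x,b\}+U(x\mm)$ with $x$ a monomial and $(x,b)$ generating, then $\beta=\{1-x',b'\}$ for some $x'\in x(1+\mm)$ and $b'\in b(1+\mm)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $U(\mm^N)=0$ for large $N$, it suffices to improve the error term by one power of $\mm$ at a time.

(1) Suppose that $\beta\in\{a,b\}+U(\mm^n)$ with $n\ge1$. Modulo $U(\mm^{n+1})$ we have
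\[
\beta\equiv\{a,b\}+\{u,a\}+\{w,b\}
\]
for some $u,w\in1+\mm^n$. Since $\{w,u\}\in U(\mm^{n+1})$, we get $\beta\equiv\{aw,bu^{-1}\}$.

(2) Suppose that $\beta\in\{1-x,b\}+U(x\mm^n)$ with $n\ge1$. Modulo $U(x\mm^{n+1})$ we have
\[
\beta\equiv\{1-x,b\}+\{1-xy,x\}+\{1-xz,b\}
\]
for some $y,z\in\mm^n$. The product of $1+xy/(1-x)$ and $1-xy$ lies in $1+x\mm^{n+1}$. So \eqref{identity} and Lemma \ref{filtration}(2) give $\{1-x,1-y\}\equiv\{1-xy,x\}$. Also $\{1-xz,1-y\}\equiv0$. Hence
\[
\beta\equiv\{(1-x)(1-xz),\ b(1-y)\},
\]
and $(1-x)(1-xz)=1-x'$ with $x'=x(1+z-xz)$.
\end{proof}

\section{Reduced norms at discrete valuations}\label{secdiscrete}

The goal of this section is to prove the equality $\RK=\Nrd$ over admissible fields, and the vanishing of $\SK_1$ when the residue field is local of characteristic $p$.

\subsection{Wild classes of period $p$}

\begin{proposition}\label{wild}
Let $E$ be admissible, and let $\beta\in\Br(E)[p]$ be wild. Then $\beta$ has index $p$, and $\beta\cup(1+\mm)=H^3(E)[p]$.
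\end{proposition}

\begin{proof}
The residue field has characteristic $p$. The extension $E(\zeta_p)/E$ has degree prime to $p$. So $\beta$ stays wild over it, its index is unchanged, and corestriction is surjective on the $p$-torsion of $H^3$. By the projection formula we may assume that $\zeta_p\in E$. We are then in case (D). We normalize $v(\pi)=1$ and write $U^m=U(\mm^m)$.

For $y=u\pi^j$ with $u$ a unit, put $\delta(y)=(\dlog\bar u,j)$. This is an element of the two-dimensional $\kappa$-vector space $\Omega^1_\kappa\oplus\kappa$. We recall two facts from \cite[Sections 2, 4 and 5]{BK86}. First,
\[
k_2/U^1\cong K_2^M(\kappa)/p\oplus\kappa^\times/\kappa^{\times p},
\]
and $K_2^M(\kappa)/p$ embeds in $\Omega^2_\kappa=0$. Second, for $m\ge1$ there is an additive surjection
\[
\rho_m\colon\Omega^1_\kappa\oplus\kappa\longrightarrow U^m/U^{m+1},\qquad \bar c\cdot\delta(y)\longmapsto\{1+c\pi^m,y\}.
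\]
The determinant of $\delta(a),\delta(b)$ is $\pm\dlog\partial(a,b)$. So $(a,b)$ is generating whenever $\partial(a,b)\notin\kappa^p$.

We now find the leading term of $\beta$. If $\beta\notin U^1$, then $\beta\in\{\pi,u\}+U^1$ for a unit $u$ with $\bar u\notin\kappa^p$. Otherwise, let $m$ be maximal with $\beta\in U^m$. Since $\beta$ is wild, $m<\epsilon$. Fix a unit $b$ with $\bar b\notin\kappa^p$.
\begin{itemize}
\item Suppose that $p\nmid m$. The relation $\{1+c\pi^m,-c\pi^m\}=0$ gives $\rho_m(d\bar c,m\bar c)=0$, so $\rho_m$ is already surjective on $\Omega^1_\kappa=\kappa\dlog\bar b$. Thus $\beta\in\{1-x,b\}+U^{m+1}$ with $v(x)=m$, and $\partial(x,b)=\bar b^{\pm m}\notin\kappa^p$.
\item Suppose that $p\mid m$, and let $v(z)=m/p$. The symbol $\{1-z^pb^i,b\}$ vanishes for $0<i<p$ by the Steinberg relation, and it lies in $U^{m+1}$ for $i=0$ by Lemma \ref{filtration}(3). So $\rho_m$ kills $\Omega^1_\kappa$, and $\beta\in\{1-x,\pi\}+U^{m+1}$ with $x=w\pi^m$ for a unit $w$. By Lemma \ref{filtration}(3) and the maximality of $m$, we have $\bar w\notin\kappa^p$. Thus $\partial(x,\pi)\notin\kappa^p$.
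\end{itemize}
Proposition \ref{absorption} applies in each case. We conclude that there are $a,b$ with $\partial(a,b)\notin\kappa^p$ such that either $\beta=\{a,b\}$, or $\beta=\{1-a,b\}$ and $0<v(a)<\epsilon$. In particular $\beta$ has index $p$.

Let $h=1+\eta$ with $v(\eta)\ge\epsilon$. We claim that $\{h,a,b\}\in\beta\cup(1+\mm)$. This is clear if $\beta=\{a,b\}$. In the other case put $y=\eta(1-a)/a\in\mm$. Since $\{h,1-y\}=0$, identity \eqref{identity} gives $\{1-a,1-y\}=-\{h,a\}$, and so $\beta\cup(1-y)=\pm\{h,a,b\}$. By Remark \ref{residue}, the classes $\{h,a,b\}$ correspond to the classes $(\chi,\partial(a,b))$, where $\chi\in H^1(\kappa,\ZZ/p)$ is arbitrary. These exhaust $\Br(\kappa)[p]$ by Proposition \ref{Albert}.
\end{proof}

\subsection{The Rost kernel}

\begin{theorem}\label{discrete}
Let $E$ be admissible and $\alpha\in\Br(E)$. Then $\RK(\alpha)=\Nrd(\alpha)$.
\end{theorem}

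The proof rests on three lemmas. For classes of index prime to $p$, the first is essentially in \cite{PPS18}.

\begin{lemma}\label{tame}
Theorem \ref{discrete} holds if $\alpha$ is tame.
\end{lemma}

\begin{proof}
Write $\alpha=\gamma+(\chi,\pi)$ and use the notation of Theorem \ref{Katolocal}(1). Let $E'/E$ be the unramified extension with residue field $\kappa'$, and let $\lambda\in\RK(\alpha)$. Restricting to $E'$ gives $v(\lambda)\gamma_{\kappa'}=0$, hence $d\mid v(\lambda)$. The reduced norm of a uniformizer of the division algebra has valuation $nd/n=d$. So we may assume that $\lambda$ is a unit.

Then $0=\alpha\cup\lambda=-(\chi,\lambda)\cup\pi$, so $\bar\lambda$ is a norm from $\kappa'$. Hence $\lambda=N_{E'/E}(w)$ for a unit $w$. Finally $w$ is a reduced norm for $\alpha_{E'}=\gamma_{\kappa'}$, by Remark \ref{residue}.
\end{proof}

In the next two lemmas, $\kappa$ has characteristic $p$.

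\begin{lemma}\label{corinj}
Let $E'/E$ be an extension of degree $p$ which is not unramified. Then $\cores\colon H^3(E')\to H^3(E)$ is injective on $p$-primary torsion.
\end{lemma}

\begin{proof}
It is enough to consider $p$-torsion. The residue field $\kappa'$ of $E'$ is $\kappa$ or $\kappa^{1/p}$. By Proposition \ref{Albert}, an element of $H^3(E')[p]$ has the form $\chi\cup u\cup\pi'$. Here $u$ is a unit, $\pi'$ is any uniformizer of $E'$, and $\chi\in H^1(\kappa',\ZZ/p)=H^1(\kappa,\ZZ/p)$.

If $\kappa'=\kappa$, we take $u\in E$. The corestriction is $\chi\cup u\cup N(\pi')$, and $N(\pi')$ is a uniformizer of $E$. If $\kappa'=\kappa^{1/p}$, we take $\pi'=\pi$. The corestriction is $\chi\cup N(u)\cup\pi$, which corresponds to $(\chi,\bar u^p)$. This is the image of $(\chi,\bar u)$ under the Frobenius isomorphism $\kappa'\to\kappa$. In both cases a nonzero class has nonzero corestriction.
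\end{proof}

Call $\lambda\in E^\times$ \emph{primitive} if $\lambda\notin E^{\times p}(1+\mm)$. Let $T$ be the group of tame $p$-primary classes. It is divisible, because $\Br(\kappa)$ and $H^1(\kappa,\QQ/\ZZ)$ are $p$-divisible in characteristic $p$.

\begin{lemma}\label{primitive}
\begin{enumerate}
\item If $\lambda$ is primitive, then $T_\lambda=\{\tau\in T\mid\tau\cup\lambda=0\}$ is divisible.
\item If $\alpha$ is $p$-primary and wild, then $\RK(\alpha)$ contains a primitive element.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We first check that $T[p]\cup\lambda=H^3(E)[p]$. Write $\lambda=u\pi^r$. If $p\nmid r$, use $\gamma\cup\lambda=r\gamma\cup\pi$ for $\gamma\in\Br(\kappa)[p]$. If $p\mid r$, then $\bar u\notin\kappa^p$. For $\chi$ of order $p$ we have $(\chi,\pi)\cup\lambda=-(\chi,u)\cup\pi$, and Proposition \ref{Albert} applies.

Now let $\tau\in T_\lambda$, and write $\tau=p\tau_1$ with $\tau_1\in T$. Then $\tau_1\cup\lambda$ is $p$-torsion. So we can move $\tau_1$ into $T_\lambda$ by adding an element of $T[p]$.

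(2) Let $q>1$ be the order of $\alpha$ modulo $T$. Choose $\tau\in T$ with $q\tau=q\alpha$. Then $(q/p)(\alpha-\tau)$ is wild of period $p$. Put $S=\alpha\cup(1+\mm)=(\alpha-\tau)\cup(1+\mm)$. By Proposition \ref{wild}, $(q/p)S=H^3(E)[p]$. It follows that $S\supset H^3(E)[q]$. Indeed, if $\xi$ has order $p^i$ with $1<p^i\le q$, then $p^{i-1}\xi=(q/p)\sigma$ for some $\sigma\in S$, and $\xi-(q/p^i)\sigma$ has smaller order.

Let $E'/E$ be a finite unramified extension splitting $q\alpha$, with residue field $\kappa'$. Choose $z\in\kappa'$ whose trace is not in $\kappa^p$. The polynomial $c\mapsto N_{\kappa'/\kappa}(1+cz)$ has a coefficient outside $\kappa^p$. So it takes a value outside $\kappa^p$ at some point of the infinite field $\kappa^p$. Hence some primitive unit $w$ is a norm from $E'$. Then $q(\alpha\cup w)=0$, so $\alpha\cup w=\alpha\cup u$ for some $u\in1+\mm$. The element $w/u$ is as required.
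\end{proof}

\begin{proof}[Proof of Theorem \ref{discrete}]
Classes of period prime to the residue characteristic are tame. By Lemma \ref{tame}, we may therefore assume that $\kappa$ has characteristic $p$ and that $\alpha$ is $p$-primary. We argue by induction on the order $q$ of $\alpha$ modulo $T$, for all admissible fields at once. The case $q=1$ is Lemma \ref{tame}, so let $q>1$.

The non-primitive elements of $\RK(\alpha)$ form a subgroup, which is proper by Lemma \ref{primitive}(2). So $\RK(\alpha)$ is generated by its primitive elements. Let $\lambda$ be one of them. Then $q\alpha\in T_\lambda$, and by Lemma \ref{primitive}(1) there is $\tau\in T_\lambda$ with $q\tau=q\alpha$. The class
\[
\beta=(q/p)(\alpha-\tau)
\]
is wild of period $p$, and $\beta\cup\lambda=0$. By Proposition \ref{wild} and Theorem \ref{MS}(2), $\lambda$ is the reduced norm of an element $\mu$ of the division algebra of degree $p$ in the class $\beta$. Let $E'$ be a maximal subfield containing $\mu$, so that $\lambda=N_{E'/E}(\mu)$.

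The extension $E'/E$ splits $\beta$, so it is not unramified. Since $\cores(\alpha_{E'}\cup\mu)=\alpha\cup\lambda=0$, Lemma \ref{corinj} gives $\mu\in\RK(\alpha_{E'})$. Moreover $(q/p)\alpha_{E'}=(q/p)\tau_{E'}$ is tame. By induction $\mu\in\Nrd(\alpha_{E'})$, and hence $\lambda\in\Nrd(\alpha)$.
\end{proof}

\subsection{Reduced Whitehead groups}

\begin{theorem}\label{SK1}
Let $E$ be admissible, with residue field a local field of characteristic $p$. In any central simple $E$-algebra $A$, every element of reduced norm $1$ is a product of commutators of $A^\times$.
\end{theorem}

For such $E$ we have $H^3(E)\cong\Br(\kappa)\cong\QQ/\ZZ$.

\begin{lemma}\label{twolocal}
Let $E$ be as in Theorem \ref{SK1}, and let $\alpha\in\Br(E)$ have period $\ell^n$. Then $\alpha$ has index $\ell^n$, and $\alpha\cup E^\times$ has order $\ell^n$.
\end{lemma}

\begin{proof}
Let $n=1$. If $\alpha$ is wild, apply Proposition \ref{wild}. Otherwise $\alpha=\gamma+(\chi,\pi)$ with $\ell\gamma=0$ and $\ell\chi=0$. If $\chi=0$, then $\alpha$ has index $\ell$ and $\alpha\cup\pi\ne0$. If $\chi\ne0$, the extension $\kappa'/\kappa$ of degree $\ell$ defined by $\chi$ splits $\gamma$, because $\kappa$ is local. So $\alpha$ has index $\ell$. Also $\alpha\cup u\ne0$ for any unit $u$ whose residue is not a norm from $\kappa'$.

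In general, apply this to $\ell^{n-1}\alpha$. It shows that $\alpha\cup E^\times$ has an element of order $\ell^n$, and that some extension of degree $\ell$ lowers the period of $\alpha$. The claim on the index follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SK1}]
The group $\SK_1(A)$ depends only on the Brauer class, and it is the product of the groups attached to the primary components. For an $\ell$-primary class, it injects into $\SK_1$ over any extension of degree prime to $\ell$; see \cite[\S23]{Dra83}. So let $D$ be a division algebra of degree $\ell^n$ with $n\ge1$, and argue by induction on $n$, for all $E$ at once.

Let $x\in D$ have reduced norm $1$, and let $M$ be a maximal subfield containing $x$. Replace $E$ by the fixed field of a Sylow $\ell$-subgroup of the Galois group of the normal closure of $M/E$. Then $M$ contains a cyclic extension $E'/E$ of degree $\ell$; let $\sigma$ generate its Galois group. The centralizer $D'$ of $E'$ is a division algebra of degree $\ell^{n-1}$ in the class $[D]_{E'}$, and it contains $x$. We have $N_{E'/E}(\Nrd_{D'}(x))=1$. By Hilbert's Theorem 90, $\Nrd_{D'}(x)=\sigma(\mu)/\mu$ for some $\mu\in E'^\times$.

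The group $[D']\cup E^\times$ lies in the cyclic group $H^3(E')[\ell^{n-1}]$. Its corestriction is $\ell\cdot([D]\cup E^\times)$, which has order $\ell^{n-1}$ by Lemma \ref{twolocal}. Hence
\[
[D']\cup E^\times=H^3(E')[\ell^{n-1}]\ni[D']\cup\mu.
\]
After multiplying $\mu$ by an element of $E^\times$, we have $[D']\cup\mu=0$. By Theorem \ref{discrete}, $\mu=\Nrd_{D'}(z)$ for some $z\in D'^\times$.

By the Skolem--Noether theorem, conjugation by some $g\in D^\times$ induces $\sigma$ on $E'$. Then $gzg^{-1}z^{-1}$ lies in $D'$ and has reduced norm $\sigma(\mu)/\mu$ there. So $x$ differs from this commutator by an element of reduced norm $1$ in $D'$, and the induction hypothesis applies.
\end{proof}

\section{Reduced norms at thin valuations}\label{secthin}

\subsection{Cohomology in degree three}

We now prove the analogue of Theorem \ref{discrete} for thin fields.

\begin{theorem}\label{thin}
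Let $L$ be a thin field and $\alpha\in\Br(L)$. Then $\RK(\alpha)=\Nrd(\alpha)$.
\end{theorem}

We begin with some notation. Let $\Gamma$ be the value group of $L$, and suppose that $\zeta_\ell\in L$. Let $H\subset L^\times/L^{\times\ell}$ be the group of classes $h$ such that $L(h^{1/\ell})/L$ is unramified. It has order at most $\ell$, since the residue field has procyclic Galois group. Units are norms from unramified extensions of $L$, so
\begin{equation}\label{units}
\{h,u\}=0\ \text{ in }K_2^M(L)/\ell\qquad(h\in H,\ u\in\OO_L^\times).
\end{equation}
If $\ell\ne p$, then $H$ is the image of $\OO_L^\times$.

Now let $\ell=p$, and let $R$ and $\Lambda$ be as in case (S). The \emph{exponent} of $cs^it^j\in\Lambda$, with $c\in R^\times$, is $(i,j)\in\FF_p^2$. Since $R/\mm$ is perfect, the elements of exponent zero form the group $\Lambda^p(1+\mm)$. By Lemma \ref{filtration}(2), a pair $(a,b)$ is therefore generating if its exponents form a basis of $\FF_p^2$.

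For $r>0$, let $I_r$ be the ideal generated by the monomials of value $\ge r$, and $I_{r+}$ the ideal generated by those of value $>r$. The values of monomials have the form $iv(s)+jv(t)$ with $i,j\ge0$, so only finitely many of them are below $\epsilon$.

\begin{lemma}\label{leading}
Let $m$ be a monomial of value $r<\epsilon$, and let $y\in\Lambda$.
\begin{enumerate}
\item If $m$ has exponent zero, then $\{1-m,y\}\in U(I_{r+})$.
\item If the exponents of $m$ and of $b\in\Lambda$ form a basis, then $\{1-m,y\}\in\ZZ\cdot\{1-m,b\}+U(I_{r+})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{filtration}(3), where $pn$ is a monomial because $p\in\Lambda$. For (2), write $y\in m^ib^j\Lambda^p(1+\mm)$, and use $\{1-m,m\}=0$ and Lemma \ref{filtration}(2).
\end{proof}

\begin{proposition}\label{K3}
Let $L$ be a thin field containing $\zeta_\ell$. Then $K_3^M(L)/\ell$ is a quotient of $H\otimes\bigwedge^2(\Gamma/\ell\Gamma)$.
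\end{proposition}

\begin{proof}
By \eqref{units} and the relation $\{y,y\}=\{-1,y\}$, the symbol $\{h,y,z\}$ with $h\in H$ defines a homomorphism on $H\otimes\bigwedge^2(\Gamma/\ell\Gamma)$. We must show that these symbols generate. If $\ell\ne p$, this holds because $\dim\Gamma/\ell\Gamma\le2$: every symbol of length three is a sum of symbols with a unit entry.

Let $\ell=p$. Given a symbol, choose $R$ such that $\Lambda$ contains its entries. Modulo $p$-th powers, $\Lambda$ is generated by $s$, $t$ and $1+\mm$, and $-1\in\Lambda^p(1+\mm)$. So the symbol lies in $V(\mm)$, where $V(I)\subset k_3$ denotes the subgroup generated by the products of $U(I)$ with $\Lambda$.

Let $m$ be a monomial of value $r<\epsilon$, and let $y,z\in\Lambda$. We claim that $\{1-m,y,z\}\in V(I_{r+})$. If $m$ has exponent zero, this is Lemma \ref{leading}(1). Otherwise, apply Lemma \ref{leading}(2) to $y$ and then to $z$. Modulo $V(I_{r+})$, the symbol becomes a multiple of $\{1-m,b,b\}=\{1-m,-1,b\}$. This lies in $V(I_{r+})$ by Lemma \ref{filtration}(2).

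Thus $V(I_r)=V(I_{r+})$ for all $r<\epsilon$. After finitely many steps we obtain $V(\mm)=V(I_\epsilon)$. Since $1+I_\epsilon$ maps into $H$, we are done.
\end{proof}

\begin{corollary}\label{H3thin}
Let $L$ be a thin field.
\begin{enumerate}
\item If $\Gamma$ has rational rank $1$, then $L$ has cohomological dimension at most $2$.
\item If $\Gamma$ has rational rank $2$, then $\cores\colon H^3(L')\to H^3(L)$ is injective for every finite extension $L'/L$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By Proposition \ref{K3} and Theorem \ref{MS}(1), we have $H^3(L',\ZZ/\ell)=0$ for every finite extension $L'$ of $L(\zeta_\ell)$. So a Sylow pro-$\ell$ subgroup of the Galois group has cohomological dimension at most $2$.

(2) Restricting to $L(\zeta_\ell)$, we see from Proposition \ref{K3} that $H^3(L)[\ell]$ has order at most $\ell$. Write $\Gamma=\ZZ v(s)\oplus\ZZ v(t)$, and let $\chi$ be an unramified character of order $\ell$. The cyclic algebra $(\chi,s)$ is a division algebra with value group $\Gamma+\ZZ v(s)/\ell$. Its reduced norms have values in $\ell\Gamma+\ZZ v(s)$, so $t$ is not one of them. By Theorem \ref{MS}(2), $(\chi,s)\cup t\ne0$. Thus $H^3(L)[\ell]$ has order exactly $\ell$, and the same holds for $L'$.

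The field $L$ is algebraic over some $F$, so its cohomological dimension is at most $3$. Hence corestriction is surjective on $H^3(-,\mu_\ell^{\otimes2})$. It is therefore bijective on the $\ell$-torsion of $H^3$ for every $\ell$.
\end{proof}

\subsection{Period and index}

\begin{proposition}\label{index}
Let $L$ be a thin field whose value group has rational rank $2$. Then every class $\beta\in\Br(L)$ of period $\ell$ has index $\ell$.
\end{proposition}

\begin{proof}
We may assume that $\zeta_\ell\in L$, and we show that $\beta$ is a symbol. Choose $R$ as in Lemma \ref{charts}, with $\Gamma=\ZZ v(s)\oplus\ZZ v(t)$, such that $\beta$ is a sum of symbols with entries in $\Lambda$. Let $h$ generate $H$.

Suppose that $\ell\ne p$. Then $\beta=n\{s,t\}+\{h,s^it^j\}$ for some integers $n,i,j$. If $\ell\mid n$, this is a symbol. Otherwise $\beta=\{s^nh^j,th^k\}$, where $nk\equiv-i\bmod\ell$.

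Suppose that $\ell=p$. Then $\beta\in n\{s,t\}+U(\mm)$ for some $n$. If $p\nmid n$, apply Proposition \ref{absorption}(1) to the pair $(s^n,t)$. If $\beta\in U(I_\epsilon)$, then $\beta=\{h,y\}$ for some $y$. In the remaining case, there is $r<\epsilon$ with $\beta\in U(I_r)$ and $\beta\notin U(I_{r+})$.

Since $v(s)$ and $v(t)$ are independent, the monomials of value $r$ are the unit multiples of a single one, say $m$. Its exponent is nonzero by Lemma \ref{leading}(1). Choose $b\in\Lambda$ whose exponent completes it to a basis. By Lemma \ref{leading}(2),
\[
\beta\in\{1-x,b\}+U(I_{r+})
\]
for some $x\in mR$. Since $\beta\notin U(I_{r+})$, we have $x\in mR^\times$. So $v(x)$ and $v(b)$ form a basis of $\Gamma/p\Gamma$, and
\[
\beta=\{1-x,b\}+\sum_{i=1}^N\{1-m_i,y_i\}\qquad\text{with }v(m_i)>v(x).
\]
Now apply Lemma \ref{charts} again, to the set consisting of $x$, $b$, the $y_i$ and the $m_i/x$. For the new ring, $x$ is a monomial and $\beta\in\{1-x,b\}+U(x\mm)$. The pair $(x,b)$ is generating, because $v$ identifies the group of exponents with $\Gamma/p\Gamma$. Proposition \ref{absorption}(2) shows that $\beta$ is a symbol.
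\end{proof}

\begin{proof}[Proof of Theorem \ref{thin}]
In rational rank $1$, use Corollary \ref{H3thin}(1) and Theorem \ref{MS}(3). In rational rank $2$, we may assume that $\alpha$ has period $\ell^n$. We argue by induction on $n$, for all $L$ at once; the case $n=0$ is trivial.

Let $\lambda\in\RK(\alpha)$. The class $\beta=\ell^{n-1}\alpha$ has index $\ell$ by Proposition \ref{index}, and $\beta\cup\lambda=0$. By Theorem \ref{MS}(2), $\lambda=N_{L'/L}(\mu)$ for some extension $L'/L$ of degree $\ell$ that splits $\beta$. Then $\cores(\alpha_{L'}\cup\mu)=0$, so $\mu\in\RK(\alpha_{L'})$ by Corollary \ref{H3thin}(2). The period of $\alpha_{L'}$ divides $\ell^{n-1}$. By induction $\mu\in\Nrd(\alpha_{L'})$, and hence $\lambda\in\Nrd(\alpha)$.
\end{proof}

\section{Applications to $p$-adic curves}\label{applications}

\subsection{The norm theorem}

\begin{theorem}\label{main}
Let $A$ be a central simple $F$-algebra with class $\alpha$, and let $\lambda\in F^\times$. The following are equivalent.
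\begin{enumerate}
\item $\lambda\in\Nrd(\alpha)$.
\item $\lambda\in\Nrd(\alpha_{F_v})$ for every divisorial valuation $v$.
\item $\lambda\in\RK(\alpha)$.
\end{enumerate}
\end{theorem}

We use the patches of \cite{HH10,HHK15}. Let $\XX$ be a model with special fiber $X$. For a closed point $P\in X$, let $F_P$ be the fraction field of $\widehat\OO_{\XX,P}$. Let $U$ be a nonempty affine open subset of an irreducible component of $X$ which meets no other component. Let $\widehat R_U$ be the $\varpi$-adic completion of $\bigcap_{P\in U}\OO_{\XX,P}$, and let $F_U$ be its fraction field. Then $F_U\subset F_P$ for every closed point $P\in U$.

\begin{lemma}\label{goodmodel}
Let $\lambda\in\RK(\alpha)$.
\begin{enumerate}
\item On any model, every component of $X$ contains an open set $U$ as above with $\lambda\in\Nrd(\alpha_{F_U})$.
\item There is a model such that $\lambda\in\Nrd(\alpha_{F_P})$ for all closed points $P\in X$.
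\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ be the degree of $A$, so that $n$-th powers are reduced norms. Let $w$ be a discrete valuation of $F$ whose completion is admissible. By Theorem \ref{discrete} and the density of $A$ in $A\otimes F_w$, we have:
\begin{itemize}
\item[($*$)] there are $a\in A^\times$ with $\Nrd(a)/\lambda$ arbitrarily close to $1$ for $w$.
\end{itemize}
In particular $\lambda$ is a reduced norm over the henselization of $F$ at $w$.

(1) Apply ($*$) to the valuation defined by the component. For any $N$, we find $a$ and $U$ with $\Nrd(a)/\lambda\in1+\varpi^N\widehat R_U$. For $N$ large, this group consists of $n$-th powers.

(2) Call a closed point $P$ \emph{bad} if $\lambda\notin\Nrd(\alpha_{F_P})$. By (1), each model has finitely many bad points. Start with any model, blow up all bad points, and repeat. If $P'$ lies above $P$, then $F_P\subset F_{P'}$, so bad points lie above bad points.

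Suppose that the process does not stop. By K\"onig's lemma, there is an infinite sequence of bad points $P_i$, each lying above the previous one. The union $V$ of their local rings $R_i$ is a valuation ring with residue field algebraic over $\FF_p$. Its rank is $1$ or $2$. Let $L$ be the henselization of $F$ at $V$. We claim that $\lambda\in\Nrd(\alpha_L)$.

If $V$ has rank $1$, then $L$ is thin and Theorem \ref{thin} applies. If $V$ has rank $2$, let $w$ be its coarsening of rank $1$. The residue field of $w$ carries a nontrivial valuation, so it is not algebraic over $\FF_p$. Hence $w$ is either trivial on $K$, or an extension of the valuation of $K$ with transcendental residue field. In both cases $w$ is discrete and $F_w$ is admissible. Since $L$ contains the henselization of $F$ at $w$, the claim follows from ($*$).

The henselization of $V$ is the union of the henselizations $R_i^h$. So $\lambda$ is a reduced norm over the fraction field of some $R_i^h$. That field is contained in $F_{P_i}$, a contradiction.
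\end{proof}

Consider the rings
\[
B_1=\OO_K[[x^{-1}]],\qquad B_2=\OO_K[x]^\wedge,\qquad B_0=B_1[x]^\wedge,
\]
where the completions are $\varpi$-adic, and let $F_i$ be the fraction field of $B_i$. Then $B_1$ and $B_2$ are closed subrings of $B_0$, and $B_0=B_1+B_2$. The field $F_0$ is admissible, its residue field is local of characteristic $p$, and $F_1$ is dense in it. Moreover $F_1\cap F_2=K(x)$; see \cite[Section 5]{HH10}.

\begin{lemma}\label{factor}
Let $F$ be a finite extension of $K(x)$, and let $G$ be the Weil restriction of $\SL_1(A)$ to $K(x)$. Then $G(F_0)=G(F_1)\,G(F_2)$.
\end{lemma}

\begin{proof}
Put $A_i=A\otimes_{K(x)}F_i$. The algebra $A_0$ is a product of central simple algebras over finite extensions of $F_0$. By Theorem \ref{SK1}, $G(F_0)$ is the commutator subgroup of $A_0^\times$. Since $A_1^\times$ is dense in $A_0^\times$, the group $G(F_1)$ is dense in $G(F_0)$. It remains to show that $G(F_1)G(F_2)$ contains a neighborhood of $1$.

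The group $G$ is connected and $K(x)$ has characteristic $0$, so $G$ is unirational. A dominant rational map from an affine space to $G$ is smooth at some rational point. After translating and restricting to a linear subspace, we get a rational map $\varphi\colon\mathbb A^d\dashrightarrow G$ over $K(x)$ which is defined and \'etale at $0$, with $\varphi(0)=1$. By the inverse function theorem over $F_0$,
\[
f(u,w)=\varphi^{-1}\big(\varphi(u)\varphi(w)\big)
\]
is given near $(0,0)$ by convergent power series with linear part $u+w$. Choose $N$ so large that $f$ is defined on $(\varpi^NB_0^d)^2$ and $f(u,w)-u-w$ is Lipschitz there with constant $|\varpi|$.

Let $z\in\varpi^NB_0^d$, and start with $u_0=w_0=0$. Suppose that $z-f(u_j,w_j)\in\varpi^{N+j}B_0^d$. Write this difference as $u'+w'$ with $u'\in\varpi^{N+j}B_1^d$ and $w'\in\varpi^{N+j}B_2^d$, and put $u_{j+1}=u_j+u'$ and $w_{j+1}=w_j+w'$. Then $z-f(u_{j+1},w_{j+1})\in\varpi^{N+j+1}B_0^d$. In the limit we obtain $u\in B_1^d$ and $w\in B_2^d$ with $\varphi(z)=\varphi(u)\varphi(w)$. As $\varphi$ is defined over $K(x)$, we have $\varphi(u)\in G(F_1)$ and $\varphi(w)\in G(F_2)$. The elements $\varphi(z)$ fill a neighborhood of $1$.
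\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (2), and (2) implies (3) by Theorem \ref{Katoglobal}. Assume (3). Take a model $\XX$ as in Lemma \ref{goodmodel}(2), and on each component of $X$ an open set $U$ as in Lemma \ref{goodmodel}(1). Let $\mathcal P$ be the complement in $X$ of these open sets. It is finite and meets every component.

By \cite[Proposition 3.3]{HHK15}, there is a finite morphism $\XX\to\mathbb P^1_{\OO_K}$ for which $\mathcal P$ is the preimage of the point $\infty$ of the special fiber. It makes $F$ a finite extension of $K(x)$. By \cite[Lemma 6.2]{HH10},
\[
F\otimes_{K(x)}F_1=\prod_{P\in\mathcal P}F_P,\qquad F\otimes_{K(x)}F_2=\prod_UF_U.
\]
So for $i=1,2$ there is an element $a_i\in A_i^\times$ with reduced norm $\lambda$, where $A_i=A\otimes_{K(x)}F_i$. By Lemma \ref{factor}, $a_1^{-1}a_2=g_1g_2$ with $g_i\in G(F_i)$. The element
\[
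a=a_1g_1=a_2g_2^{-1}
\]
lies in $A_1\cap A_2=A$, and $\Nrd(a)=\lambda$.
\end{proof}

\subsection{Groups of classical type}

As usual, classical type means that all absolutely almost simple factors have type $A$, $B$, $C$ or $D$, with trialitarian $D_4$ excluded.

\begin{theorem}\label{classical}
Assume that $p$ is odd, and let $G$ be a semisimple simply connected $F$-group of classical type. Then $H^1(F,G)\to\prod_vH^1(F_v,G)$ has trivial kernel, where $v$ runs over the discrete valuations of $F$.
\end{theorem}

\begin{proof}
A class that is trivial at all discrete valuations keeps this property over every finite extension of $F$. By Shapiro's lemma, we may assume that $G$ is absolutely almost simple. For odd $p$, the theorem is known in types $B$, $C$ and $D$, and in type $A_n$ when $p\nmid n+1$; see \cite{PS20}, which builds on \cite{Pre13,Hu14,PPS18}. Inner type $A$ is Theorem \ref{main}.

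There remains $G=\SU(A,\tau)$, where $A$ is central simple over a quadratic field extension $Z/F$ and $\tau$ is a unitary involution. Let $\xi\in H^1(F,G)$ be locally trivial. Over $Z$ the group becomes $\SL_1(A)$, so $\xi_Z$ is trivial by Theorem \ref{main}. By \cite{Bla11}, a torsor under a simply connected group of classical type is trivial if it becomes trivial over extensions of coprime degrees. So it suffices to trivialize $\xi$ by an extension of odd degree.

Take a finite Galois extension of $F$ which contains $Z$ and splits $A$, and replace $F$ by the fixed field of a Sylow $2$-subgroup. Then $G=\SU(h)$, where $h$ is a hermitian form of some rank $r$ over a division algebra $D$ of $2$-power degree with a unitary involution. Let $h'$ be the sum of $h$ and $k$ hyperbolic planes, where $p\nmid r+2k$. The known case applies to $\SU(h')$, so the image of $\xi$ in $H^1(F,\SU(h'))$ is trivial.

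By Witt cancellation, the image of $\xi$ in $H^1(F,\mathrm U(h))$ is then trivial. So $\xi$ is the coboundary of an element $z\in Z^\times$ of norm $1$, for the sequence
\[
1\longrightarrow\SU(h)\longrightarrow\mathrm U(h)\overset{\Nrd}{\longrightarrow}R^1_{Z/F}\mathbb G_m\longrightarrow1.
\]
Comparing with the same sequence for $h'$, we get $z\in\Nrd(\mathrm U(h')(F))$. By \cite[Proposition 6.1]{Mer96}, both $\Nrd(\mathrm U(h)(F))$ and $\Nrd(\mathrm U(h')(F))$ equal $\{y/\tau(y)\mid y\in\Nrd(D^\times)\}$. Hence $\xi$ is trivial.
\end{proof}

\begin{thebibliography}{HHKP19}

\bibitem[Abh56]{Abh56} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. 78 (1956).

\bibitem[Bla11]{Bla11} J. Black, \emph{Zero cycles of degree one on principal homogeneous spaces}, J. Algebra 334 (2011).

\bibitem[BK86]{BK86} S. Bloch and K. Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

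\bibitem[CTPS12]{CTPS12} J.-L. Colliot-Th\'el\`ene, R. Parimala and V. Suresh, \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. 87 (2012).

\bibitem[Dra83]{Dra83} P. Draxl, \emph{Skew fields}, London Math. Soc. Lecture Note Ser. 81, 1983.

\bibitem[GP23]{GP23} P. Gille and R. Parimala, \emph{A local-global principle for twisted flag varieties}, arXiv:2301.07572.

\bibitem[GS17]{GS17} P. Gille and T. Szamuely, \emph{Central simple algebras and Galois cohomology}, second edition, Cambridge Univ. Press, 2017.

\bibitem[HH10]{HH10} D. Harbater and J. Hartmann, \emph{Patching over fields}, Israel J. Math. 176 (2010).

\bibitem[HHKP19]{HHKP19} D. Harbater, J. Hartmann, V. Karemaker and F. Pop, \emph{A comparison between obstructions to local-global principles over semiglobal fields}, arXiv:1903.08007.

\bibitem[HHK15]{HHK15} D. Harbater, J. Hartmann and D. Krashen, \emph{Local-global principles for torsors over arithmetic curves}, Amer. J. Math. 137 (2015).

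\bibitem[Hu14]{Hu14} Y. Hu, \emph{Hasse principle for simply connected groups over function fields of surfaces}, J. Ramanujan Math. Soc. 29 (2014).

\bibitem[HW20]{HW20} Y. Hu and Z. Wu, \emph{On the Rost divisibility of henselian discrete valuation fields of cohomological dimension 3}, Ann. K-Theory 5 (2020).

\bibitem[JW90]{JW90} B. Jacob and A. Wadsworth, \emph{Division algebras over Henselian fields}, J. Algebra 128 (1990).

\bibitem[Kat79]{Kat79} K. Kato, \emph{A generalization of local class field theory by using $K$-groups, I}, J. Fac. Sci. Univ. Tokyo 26 (1979).

\bibitem[Kat82]{Kat82} K. Kato, \emph{Galois cohomology of complete discrete valuation fields}, Lecture Notes in Math. 967, 1982.

\bibitem[Kat86]{Kat86} K. Kato, \emph{A Hasse principle for two dimensional global fields}, J. Reine Angew. Math. 366 (1986).

\bibitem[Kra10]{Kra10} D. Krashen, \emph{Field patching, factorization, and local-global principles}, in: Quadratic forms, linear algebraic groups, and cohomology, Springer, 2010.

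\bibitem[Meh19]{Meh19} V. Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. 155 (2019).

\bibitem[Mer96]{Mer96} A. Merkurjev, \emph{The norm principle for algebraic groups}, St. Petersburg Math. J. 7 (1996).

\bibitem[MS82]{MS82} A. Merkurjev and A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).

\bibitem[PPS18]{PPS18} R. Parimala, R. Preeti and V. Suresh, \emph{Local-global principle for reduced norms over function fields of $p$-adic curves}, Compos. Math. 154 (2018).

\bibitem[PS14]{PS14} R. Parimala and V. Suresh, \emph{Period-index and $u$-invariant questions for function fields over complete discretely valued fields}, Invent. Math. 197 (2014).

\bibitem[PS20]{PS20} R. Parimala and V. Suresh, \emph{Local-global principle for unitary groups over function fields of $p$-adic curves}, arXiv:2004.10357.

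\bibitem[Pre13]{Pre13} R. Preeti, \emph{Classification theorems for hermitian forms, the Rost kernel and Hasse principle over fields with $cd_2(k)\le3$}, J. Algebra 385 (2013).

\bibitem[Sus85]{Sus85} A. Suslin, \emph{Algebraic $K$-theory and the norm-residue homomorphism}, J. Soviet Math. 30 (1985).

\bibitem[Voe11]{Voe11} V. Voevodsky, \emph{On motivic cohomology with $\ZZ/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem[Wan50]{Wan50} S. Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. 72 (1950).

\end{thebibliography}

\end{document}
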